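\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\mathrm{d}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{corr}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}

\title{\bf Local limits of maps with arbitrary face degrees and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
We determine the local limit of a uniform map, bipartite or not, with prescribed genus and face degrees. The only hypothesis is that the genus and the number of faces of each degree, divided by the number of edges, converge. Odd faces are allowed, and the limit may have faces or vertices of infinite degree. Its law is explicit in terms of the maximizer of a function of two real variables, and local statistics concentrate exponentially fast. The same maximum gives the number of such maps up to a subexponential factor. This proves a conjecture of Budzinski and Louf, and extends both their local limit theorem for bipartite maps and its later improvement by Budzinski.

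\section{Introduction}

\paragraph{Planar maps.}
The local limit of a large random map describes what is seen at bounded distance from a uniformly chosen edge. The first example was the Uniform Infinite Planar Triangulation of Angel and Schramm~\cite{AS}. For planar maps with critical Boltzmann weights on the faces, local limits were obtained by Stephenson~\cite{St}, and Budd~\cite{Budd} described them through the lazy peeling process. We refer to~\cite{Cur} for this theory.

\paragraph{Maps of high genus.}
When the genus is proportional to the size, the limits become hyperbolic. This was shown for maps with one face by Angel, Chapuy, Curien and Ray~\cite{ACCR}, and for triangulations by Budzinski and Louf~\cite{BL1}, where the limits are the triangulations introduced by Curien~\cite{PSHT}. Budzinski and Louf then treated bipartite maps with prescribed face degrees~\cite[Theorem 1]{BL2}. They made three assumptions: the number of vertices is of the order of the number of edges, the degree of the root face is tight, and its limit law has finite mean. Budzinski~\cite{B24} removed the third one and added a law of large numbers for patterns. His theorem is the most general one that we know of. In both works, the dependence of the limit on the genus is not explicit. More recently, Lions~\cite{Lions} studied triangulations with boundaries of sublinear total length, and predicted that a linear total length should produce infinitely many infinite faces.

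In this paper we remove the two remaining assumptions as well as bipartiteness, and we compute the limit.

\paragraph{The models.}
All maps are rooted and orientable. We treat two models together: general maps ($\kappa=1$) and bipartite maps ($\kappa=2$). In a face degree sequence $\ff=(f_j)_{j\ge1}$, the term $f_j$ is the number of faces of degree $j$ (not $2j$ as in~\cite{BL2}). The numbers of edges and vertices of a map with genus $g$ and face degrees $\ff$ are
\[ |\ff|=\frac12\sum_j jf_j,\qquad V(\ff,g)=2-2g+|\ff|-\sum_j f_j.\]
Let $\beta_g(\ff)$ be the number of such maps in the model, and let $M_{\ff,g}$ be a uniform one. We say that a sequence $(\ff^n,g_n)$ \emph{has parameters} $(\al,\theta)$ if $|\ff^n|=n$, $\beta_{g_n}(\ff^n)>0$, and
\[ f_j^n/n\to\alpha_j\quad\text{for all }j\ge 1,\qquad g_n/n\to\theta .\]
Here $n$ may run along any infinite set of integers. We put
\[ v=1-2\theta-\sum_j\alpha_j,\qquad \pi_j=\frac{j\alpha_j}{2},\qquad \pi_\infty=1-\sum_{j\geq 1}\pi_j .\]
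Thus $v$ is the asymptotic number of vertices per edge, and $\pi$ is the limit law of the degree of the root face. The parameter set is defined by $\alpha_j,\theta,v,\pi_\infty\ge0$, and is compact for the product topology.

\paragraph{The Boltzmann weights.}
Let $T=\{(a,b): 0\le b\le a,\ a+b\le1\}$. For $(a,b)\in T$, let $X$ be the random walk started at $0$ whose steps are $+1$, $-1$, $0$ with probabilities $a$, $b$, $s=1-a-b$. Set
\[ u_i=\P(X_i=0),\qquad h_j=\sum_{i=0}^{j-1}u_i,\qquad \Lambda=\frac{a-b}{\log(a/b)},\]
where $\Lambda$ is extended to $T$ by continuity. With the convention $0^0=1$, define
\begin{equation}\label{eq:G}
G(a,b)=G_{\al,\theta}(a,b)=(a-b)^{2\theta}\,\Lambda^{v}\,\frac{h_2}{2}\,\prod_{j\ge1}\Big(\frac{j}{h_j}\Big)^{\alpha_j}.
\end{equation}
Let $(a,b)$ be a point of $T$ where $G$ is maximal. It is unique unless $\pi_2=1$ (Proposition~\ref{prop:unique}), and in that case the choice is irrelevant. We put
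\begin{equation}\label{eq:weights}
t=\frac{h_2}{2}\,v\Lambda,\qquad q_j=\frac{h_2}{h_j}\,\pi_j,\qquad y=(a-b)\,h_2\,\pi_\infty .
\end{equation}

\paragraph{Local limits in all regimes.}
A \emph{disc} is a rooted, simply connected surface with boundary, obtained from finitely many polygons of finite or infinite degree by gluing finitely many pairs of sides. Its weight $w(m)$ is the product of a factor $t$ for each internal vertex and a factor $q_j$ for each face of finite degree $j$. Precise definitions, including that of the local topology, are in Section~\ref{sec:defs}.

\begin{thm}\label{thm:local}
In either model, let $(\ff^n,g_n)$ have parameters $(\al,\theta)$. There is a random infinite map $\MM=\MM_{\al,\theta}$, unique in law, such that for every disc $m$,
\begin{equation}\label{eq:law}
\P(m\subset\MM)=\begin{cases} w(m)\,h_p/h_2 &\text{if $m$ has finite perimeter $p$,}\\ w(m)\,\pi_\infty\, y^{r-1} &\text{if $m$ has $r\ge1$ infinite faces.}\end{cases}
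\end{equation}
The maps $M_{\ff^n,g_n}$ converge in distribution to $\MM$ for the local topology. Moreover, for every continuous function $F$ and every $\eps>0$, there is $\eta>0$ such that for $n$ large,
\begin{equation}\label{eq:conc}
\P\Big(\Big|\frac1{2n}\sum_d F(M_{\ff^n,g_n},d)-\E[F(\MM)]\Big|\ge\eps\Big)\le e^{-\eta n},
\end{equation}
where the sum is over the $2n$ possible roots $d$. Almost surely, all vertex degrees of $\MM$ are finite if $v>0$, and all are infinite if $v=0$.
\end{thm}

\begin{itemize}
\item Every sequence whose size tends to infinity has a subsequence with parameters. The theorem therefore describes all possible local limits in the two models. The main theorem of~\cite{B24} is the case $\kappa=2$, $\pi_\infty=0$, $v>0$.
\item The limit does not depend on $\kappa$. In particular, maps with even faces and bipartite maps look the same locally.
\item If $\theta>0$ and $\pi_\infty>0$, then $y>0$ and $\MM$ has infinitely many infinite faces, as expected in~\cite{BL2}. This is also the behaviour predicted in~\cite{Lions}, although the boundaries there are simple, whereas our large faces need not be.
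\item For triangulations, the critical point equations~\eqref{eq:bal} below give, with $h=ab/(a+b)^2$,
\[ \frac v2=\frac{h}{(1+8h)\sqrt{1-4h}}\log\frac{1+\sqrt{1-4h}}{1-\sqrt{1-4h}},\]
which is the relation found in~\cite{BL1}.
\end{itemize}

\paragraph{The case of even faces.}
The infinite bipartite Boltzmann planar maps of~\cite[Theorem 3]{BL2} are parametrized by the law of the root face and a number $\omega\ge1$. We can now say which $\omega$ corresponds to a given genus.

\begin{corr}\label{cor:even}
Assume that $v>0$ and that $\alpha_j=0$ for all odd $j$. Then $a+b=1$, and $\omega=1/(4ab)$ is the unique solution in $[1,\infty)$ of
\begin{equation}\label{eq:omega}
v=\frac{\operatorname{arccosh}\sqrt\omega}{\sqrt{\omega(\omega-1)}}\Bigg(1-\sum_{j\ge1}\frac{\pi_{2j}\binom{2j-1}{j}}{\sum_{i=0}^{j-1}\binom{2i}{i}(4\omega)^{j-1-i}}\Bigg),
\end{equation}
where the first factor is $1$ at $\omega=1$. If also $\pi_\infty=0$, then $\MM$ is the map $\MM_{\q^{(\omega)}}$ of~\cite{BL2}.
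\end{corr}

For $\al=0$, this is equivalent to the equation of~\cite{ACCR} for maps with one face.

\paragraph{Asymptotic enumeration.}
We deduce Theorem~\ref{thm:local} from the following estimate.

\begin{thm}\label{thm:count}
In either model, if $(\ff^n,g_n)$ has parameters $(\al,\theta)$, then
\[ \beta_{g_n}(\ff^n)=(n/\kappa)^{2g_n}\exp\big(n\,\varphi(\al,\theta)+o(n)\big),\]
where
\[ \varphi(\al,\theta)=-2\theta-v\log v-\sum_{j\ge1}\alpha_j\log\alpha_j-\log\max_T G_{\al,\theta}.\]
\end{thm}

For bipartite maps with $\pi_\infty=0$ and $\sum j^2\alpha_j<\infty$, the existence of such a function is Conjecture 2 in the arXiv version of~\cite{BL2}. The case of triangulations is in~\cite{BL1}.

\paragraph{Sketch of the proofs.}
In~\cite{BL1,BL2}, enumerative results are derived from the local limit, whose proof uses recursions coming from integrable hierarchies. We go in the opposite direction, and use only Tutte's equation.

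We first show that the Boltzmann partition function in genus $g$ grows like $(2g)!\,(\kappa A)^{-2g}$ for an explicit $A$. In the physics of matrix models, $A$ is known as an instanton action, and growth of this form is predicted there~\cite{David,MSW}. See~\cite{BEG} for general rigorous upper bounds of order $(2g)!\,C^g$. Our upper bound comes from a differential inequality obtained by summing over the number of boundaries. For the lower bound, we force the total boundary length, which behaves like a random walk, to follow its optimal trajectory. Other comparisons of large genus recursions with random walks appear in~\cite{Agg,EFLW}. Two surgery operations then give Theorem~\ref{thm:count}.

To reach the local limit, we replace $\eps n$ occurrences of one pattern by another, so that the error $e^{o(n)}$ becomes harmless. Pattern exchanges go back to Kesten~\cite{Kesten}. Lions~\cite{Lions} used linearly many occurrences and crude estimates to prove local planarity, and our proof of planarity is the same. The exact value of $\varphi$ allows us to obtain the Boltzmann weights as well. Large deviation estimates for patterns in planar triangulations were proved in~\cite{B22}.

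\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} contains the definitions and the properties of the weights. Section~\ref{sec:boltz} deals with partition functions, and Section~\ref{sec:count} proves Theorem~\ref{thm:count}. Section~\ref{sec:markov} studies subsequential limits, and Section~\ref{sec:end} identifies them. Three computations are postponed to the appendix.

\section*{Index of notations}
\begin{itemize}\setlength{\itemsep}{0pt}
\item $\kappa$: equal to $1$ for general maps and $2$ for bipartite maps.
\item $\alpha_j,\theta,v$: limits of the number of faces of degree $j$, the genus and the number of vertices, divided by the number of edges.
\item $s=1-a-b$, $R=ab$, $c=s+2\sqrt R$, $H_j=(a-b)h_j$. We have $c\le1$, with equality if and only if $a=b$.
\item $t,\q$: weights of vertices and faces.
\item $Z_g$, $W_p$: partition functions (Section~\ref{sec:tutte}).
\item $\gamma$, $y(x)$, $A$: quantities attached to the weights (Section~\ref{sec:bal}).
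\item $C$: a constant independent of $n$, which may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions: maps, patterns and local topology}\label{sec:defs}

\paragraph{Maps.}
A \emph{map} is a finite or countable set of \emph{sides}, one of which is the root, with a permutation $\tau$ and a fixed-point-free involution $\iota$ which together act transitively. Maps are considered up to isomorphism. The faces, edges and vertices are the orbits of $\tau$, $\iota$ and $\tau\iota$. A map is bipartite if its sides have a $2$-colouring which is reversed by both $\tau$ and $\iota$.

Join each side $d$ to $\tau d$ and $\iota d$ by labelled arrows. Two maps are close for the \emph{local topology} if these labelled graphs agree on a large ball around the root. The space of maps is compact. If the limit has finite vertex degrees, convergence implies that of the balls for the usual graph distance. If its faces are finite too, it is the local convergence of~\cite{BL2}.

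\paragraph{Patterns.}
A \emph{pattern} is defined like a map, except that $\iota$ is only defined on a finite set of \emph{glued} sides, and that at least one side is \emph{free}, i.e.\ not glued. It has finitely many faces, which may be infinite. An \emph{internal vertex} is a cycle of $\tau\iota$ made of glued sides. If $d$ is free, let $\widehat\tau d$ be the first free side among $\tau d,(\tau\iota)\tau d,(\tau\iota)^2\tau d,\dots$ The orbits of $\widehat\tau$ are the \emph{holes}, and the \emph{perimeter} of a hole is its cardinality.

Closing each infinite face by one extra side at infinity turns a pattern into a compact surface with boundary, whose genus is the genus of the pattern. Each boundary component is either a hole of finite perimeter $p$, or a cycle of $r\ge1$ infinite holes separated by sides at infinity. The \emph{type} of the pattern records these numbers $p$ and $r$ for all components. A \emph{disc} is a pattern of genus $0$ with one boundary component. The weight $w(m)$ of any pattern is defined as for discs.

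We write $m\subset M$ if there is a root-preserving injection from the sides of $m$ to those of $M$ which commutes with $\tau$ and $\iota$ wherever they are defined. A \emph{truncation} $\overline m$ of $m$ keeps from each infinite face only a finite interval, called a \emph{segment}, long enough for the root and the glued sides of that face to lie in its interior. We define $\overline m\subset M$ in the same way. This event is open and closed, and decreases to $\{m\subset M\}$ as the truncation grows. An \emph{occurrence} of $\overline m$ in $M$ is such an injection with no condition on the root. It is determined by the image of any one side, so it intersects a bounded number of other occurrences.

\subsection{Combinatorial enumeration}\label{sec:tutte}

\paragraph{Existence of maps.}
Given faces of degrees $j_1,\dots,j_k$ with $P=2+\sum(j_i-2)\ge0$, we can glue them along a tree, in decreasing order of degree, leaving $P$ free sides. \emph{Folding}, i.e.\ gluing two consecutive free sides, creates an internal vertex and decreases $P$ by $2$. Next, the number of one-face maps of the model with genus $h$ and $\kappa$ vertices is $\frac{(4h)!}{4^h(2h+1)!}$ for $\kappa=1$~\cite{WL}, and $\frac{(2h)!}{h+1}$ for $\kappa=2$~\cite{Boc}. In both cases it is at least $\frac{(2h)!}{2h+1}$. Combining these constructions, $\beta_g(\ff)>0$ as soon as $|\ff|$ is a positive integer, all degrees are multiples of $\kappa$, and $V(\ff,g)\ge\kappa$.

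\paragraph{Tutte's equation.}
Let $t$ and $\q=(q_j)$ be nonnegative weights, with $q_j=0$ for odd $j$ if $\kappa=2$. Consider the finite maps of genus $g$ with $k$ distinct numbered faces of degrees $p_1,\dots,p_k$, called \emph{boundaries}. Each boundary has a marked side, the first of which is the root. If $\kappa=2$, the marked sides have the same colour. Such a map receives a factor $t$ per vertex and $q_j$ per other face of degree $j$, and we denote the total weight by $Z_g(p_1,\dots,p_k)$. We write $W_p=Z_0(p)$, and $W_0=t$ for the map reduced to a vertex. All other terms with a zero entry vanish. Removing the root edge gives, for $p\ge1$ and $L=(\ell_1,\dots,\ell_{k-1})$, the classical equation (see~\cite{WL,Eyn})
\begin{multline}\label{eq:tutte}
Z_g(p,L)=\sum_j q_jZ_g(p+j-2,L)+\sum_i\frac{\ell_i}{\kappa}Z_g(p+\ell_i-2,L\setminus\ell_i)\\
+\sum_{p'+p''=p-2}\Big(Z_{g-1}(p',p'',L)+\sum_{\substack{g'+g''=g\\L'\sqcup L''=L}}Z_{g'}(p',L')Z_{g''}(p'',L'')\Big).
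\end{multline}
Here and below, boundary lengths are multiples of $\kappa$. Planar maps with even faces are bipartite, so $W_p$ does not depend on the model.

\paragraph{Pointed planar maps.}
Consider the polynomials with nonnegative coefficients
\[ u_i(s,R)=[z^0](z+s+R/z)^i,\qquad \bar u_i(s,R)=[z^1](z+s+R/z)^i,\]
and the system
\begin{equation}\label{eq:bal}
s=\sum_j q_j\,u_{j-1},\qquad R=t+\sum_j q_j\,R\,\bar u_{j-1}.
\end{equation}
We use the following consequence of the Bouttier--Di Francesco--Guitter bijection~\cite{BDG}; see also~\cite[Proposition 2 and its proof]{Budd}. \emph{If $(s_0,R_0)$ is the least nonnegative solution of~\eqref{eq:bal}, then}
\begin{equation}\label{eq:BDG}
\partial_tW_p=u_p(s_0,R_0)\qquad\text{for all }p\ge0,
\end{equation}
where the derivative is taken term by term. In particular $W_p\le t\,\partial_tW_p\le t(s_0+2\sqrt{R_0})^p$.

\subsection{The lazy peeling process}\label{sec:peel}

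To \emph{fill} a hole of perimeter $\ell$ with a finite map having a boundary of degree $\ell$ means to substitute the sides of the hole for those of the boundary. This multiplies the two weights. Following~\cite{Budd}, the \emph{children} of a disc $m$ at a free side $d$ are the discs obtained in one of two ways:
\begin{itemize}
\item by gluing to $d$ a new face of degree $j\in\{1,2,\dots,\infty\}$;
\item by gluing $d$ to $\widehat\tau^{\pm(\ell+1)}d$ for some $\ell\ge0$, and filling the enclosed hole with a planar map counted by $W_\ell$. If $m$ has finite perimeter $p$, we require $\ell\le p-3$.
\end{itemize}
An infinite map contains at most one of these children.

Every disc can be built from its root face by such steps. Indeed, first glue its faces along a spanning tree. Since the final result is a disc, the remaining pairs of sides do not cross, and each of them encloses only sides that are to be glued. They can therefore be glued by successive foldings.

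\subsection{Balanced weights}\label{sec:bal}

For $(a,b)\in T$, we evaluate $u_i$ and $\bar u_i$ at $s=1-a-b$ and $R=ab$. Then $X_i$ equals $0,1,-1$ with probabilities $u_i$, $a\bar u_i$, $b\bar u_i$. It follows that $\E[\operatorname{sgn}X_{i+1}-\operatorname{sgn}X_i]=(a-b)u_i$, so
\[ H_j:=(a-b)h_j=\E[\operatorname{sgn}X_j].\]
Differentiating with respect to the law of each of the $j$ steps gives
\begin{equation}\label{eq:dH}
\partial_aH_j=j(u_{j-1}+b\bar u_{j-1}),\qquad \partial_bH_j=-j(u_{j-1}+a\bar u_{j-1}).
\end{equation}
At $a=b$, the first derivative is also equal to $h_j$. By homogeneity in $(s,\sqrt R)$, we get on all of $T$, with $c=s+2\sqrt R$,
\begin{equation}\label{eq:hom}
j(u_{j-1}+\sqrt R\,\bar u_{j-1})=\sum_{i=0}^{j-1}u_ic^{j-1-i}\le h_j .
\end{equation}

\begin{defn}
The weights $(t,\q)$ are \emph{balanced} at $(a,b)\in T$ if~\eqref{eq:bal} holds and
\[ \gamma:=h_2-\sum_jq_jh_j\ge0 .\]
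\end{defn}

Since $h_2=1+s$, we then also have $\gamma=1-\sum_jq_jh_{j-1}$. In particular $q_2\le1$. If $q_2=1$, then $t$, $\gamma$ and all the other $q_j$ vanish. The next three lemmas are proved in the appendix.

\begin{lem}\label{lem:max}
The maximum of $G_{\al,\theta}$ is attained and positive. Both this maximum and $\varphi$ are continuous in $(\al,\theta)$. At every maximizer, the weights~\eqref{eq:weights} are balanced, with $\gamma=h_2\pi_\infty$. Moreover $t>0$ if $v>0$, and $a>b$ if $\theta>0$.
\end{lem}

\begin{lem}\label{lem:least}
If the weights are balanced at $(a,b)$ and $q_2<1$, then $(s,R)$ is the least nonnegative solution of~\eqref{eq:bal}.
\end{lem}

\begin{lem}\label{lem:action}
Let the weights be balanced at $(a,b)$, with $t>0$.
\begin{enumerate}
\item If $a>b$, define for $x\in[c,1]$
\[ y(x)=1-\sum_jq_jx^{j-2}-2\sum_{\ell\ge0}W_\ell x^{-\ell-2},\qquad A=\int_c^1xy(x)\,\dd x .\]
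Then $xy(x)=\gamma(x)\sqrt{(x-s)^2-4R}$, where $\gamma(x)\in[\gamma,1]$ is continuous, and positive for $x<1$. Moreover
\begin{equation}\label{eq:A}
A=\frac{H_2}{2}-\sum_jq_j\frac{H_j}{j}-t\log\frac ab .
\end{equation}
\item Assume that $\gamma>0$ and that $\q$ has finite support. Under small perturbations of the weights which preserve the support, $(s,R)$ extends to a smooth nonnegative solution of~\eqref{eq:bal}. If $a>b$, the perturbed weights are balanced. At the original weights,
\[ \dd A=-\log\frac ab\,\dd t-\sum_j\frac{H_j}{j}\,\dd q_j\quad\text{if }a>b,\qquad \gamma\,\dd c=\frac{\dd t}{a}+\sum_j\frac{h_j}{j}\,\dd q_j\quad\text{if }a=b .\]
\end{enumerate}
\end{lem}

For the weights~\eqref{eq:weights} with $v>0$ and $a>b$, we have $t\log(a/b)=vH_2/2$ and $q_jH_j/j=\alpha_jH_2/2$, so that
\begin{equation}\label{eq:Atheta}
A=\theta H_2 .
\end{equation}
As $A>0$, it follows that when $v>0$, we have $a=b$ if and only if $\theta=0$.

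The first two identities below say that the peeling transitions given by~\eqref{eq:law} sum to one. Their proof follows~\cite{Budd} and the proof of~\cite[Theorem 3]{BL2}.

\begin{lem}\label{lem:harm}
For balanced weights and $p,p'\ge1$, we have
\begin{align}
h_p&=\sum_jq_jh_{p+j-2}+2\sum_{\ell=0}^{p-2}W_\ell h_{p-2-\ell}+\gamma,\label{eq:harm}\\
1&=\sum_jq_j+2\sum_{\ell\ge0}W_\ell+(a-b)\gamma,\label{eq:mass}\\
Z_0(p,p')&\le p'/2.\label{eq:cyl}
\end{align}
\end{lem}

\begin{proof}
The case $q_2=1$ is trivial. Otherwise, differentiate the planar case of~\eqref{eq:tutte} in $t$. By~\eqref{eq:BDG} and Lemma~\ref{lem:least}, for $i\ge1$,
\[ u_i=\sum_jq_ju_{i+j-2}+2\sum_{\ell=0}^{i-2}W_\ell u_{i-2-\ell}.\]
Summing over $1\le i<p$ and adding $1=\sum_jq_jh_{j-1}+\gamma$ gives~\eqref{eq:harm}.

Now divide by $h_p$ and let $p\to\infty$. We have $1/h_p\to a-b$, and $h_{p+i}/h_p\to1$ for fixed $i$. Fatou's lemma shows that $\sum W_\ell<\infty$. The Markov property of $X$ gives $h_{p+j}\le h_p+h_j$, so dominated convergence yields~\eqref{eq:mass}.

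Finally, \eqref{eq:tutte} gives
\[ Z_0(p,p')\le\sum_jq_jZ_0(p+j-2,p')+2\sum_{\ell=0}^{p-2}W_\ell Z_0(p-2-\ell,p')+2W_{p+p'-2}\,\frac{p'}2 .\]
The coefficients on the right sum to at most $1$ by~\eqref{eq:mass}. Hence~\eqref{eq:cyl} holds for the sums restricted to maps with at most $N$ edges, by induction on $N$.
\end{proof}

\section{Boltzmann maps of large genus}\label{sec:boltz}

Our goal in this section is to estimate $Z_g:=\sum_pZ_g(p)$.

\begin{prop}\label{prop:Z}
Let the weights be balanced at $(a,b)$, with $t>0$ and $a>b$. Then $Z_g$ is finite for all $g$, and as $g\to\infty$,
\[ Z_g\le(2g)!\,(\kappa A)^{-2g}e^{o(g)} .\]
If moreover $\gamma>0$ and $\q$ has finite support, then $Z_g=(2g)!\,(\kappa A)^{-2g}e^{o(g)}$.
\end{prop}

\subsection{The upper bound}

For $\chi\ge-1$, consider the maps equipped with a set of $k\ge1$ boundaries which contains the root face, such that $2g-2+k=\chi$. This time the boundaries are not numbered, and only the root side is marked. Let $U_\chi(x)$ be the sum of their weights multiplied by $x^{-P}$, where $P$ is the total degree of the boundaries. We restrict all these sums to maps with at most a fixed number of edges, so that they are finite. Our bounds will not depend on this number.

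Remove the root edge. If its other side is not on a boundary, a face of degree $j$ is absorbed and $P$ becomes $P+j-2$. If it is a bridge, we get two maps with $\chi'+\chi''=\chi-1$. Otherwise we get a map counted by $U_{\chi-1}$, of total boundary degree $P'=P-2$, and there are at most $P'/\kappa+1$ ways to put the edge back. Move to the left the terms of the first kind, and the terms of the second kind with $\chi'=-1$ or $\chi''=-1$. For $\chi\ge0$ we obtain
\begin{equation}\label{eq:ric}
x^2y(x)\,U_\chi\le-\frac x\kappa U'_{\chi-1}+U_{\chi-1}+\sum_{i=0}^{\chi-1}U_iU_{\chi-1-i}.
\end{equation}

Fix $c<x_0<x_1<1$. On $[x_0,x_1]$ the function $y$ is bounded below. Since $W_p\le tc^p$, the case $\chi=0$ shows that $U_0$ is bounded. Take as a new variable $\xi=\kappa\int_{x_0}^xx'y(x')\,\dd x'$, which ranges over an interval $[0,\xi_1]$. Then~\eqref{eq:ric} becomes
\[ U_\chi\le-\partial_\xi U_{\chi-1}+CU_{\chi-1}+C\sum_{0\le i\le(\chi-1)/2}U_iU_{\chi-1-i}.\]
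Let $I_\chi=\int_0^{\xi_1}U_\chi\,\xi^\chi\,\dd\xi$. As $U_i$ is nonincreasing,
\begin{equation}\label{eq:mono}
U_i(\xi)\,\xi^{i+1}\le(i+1)I_i .
\end{equation}
For $\chi\ge1$, multiply the previous inequality by $\xi^\chi$ and integrate by parts. The boundary term is nonpositive, so
\[ I_\chi\le(\chi+C)I_{\chi-1}+C\sum_{0\le i\le(\chi-1)/2}(i+1)I_iI_{\chi-1-i}.\]
We fix $C$ such that also $I_0\le C$, and put $K=8+8C+16C^2$ and $(K)_\chi=K(K+1)\cdots(K+\chi-1)$. Then $I_\chi\le C(K)_\chi/(\chi+1)^3$ by induction. Indeed, using $(K)_i(K)_{\chi-1-i}\le(K)_{\chi-1}$ and $\chi-i\ge(\chi+1)/2$, the right-hand side above is at most
\[ \frac{C(K)_{\chi-1}}{(\chi+1)^3}\,\big(\chi+7+8C+16C^2\big).\]
By~\eqref{eq:mono} at $x_1$, the value of $U_\chi$ at $x=1$ is at most $C\chi^K\chi!\,\xi_1^{-\chi-1}$. This remains true without the restriction on the number of edges, and then $Z_g\le U_{2g-1}(1)$. Since $\xi_1\to\kappa A$ as $x_0\to c$ and $x_1\to1$, the upper bound follows. The finiteness of $Z_0$ comes from~\eqref{eq:mass}. \qed

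\subsection{The lower bound}

\paragraph{A recursion for the total boundary length.}
Define a measure on $\mathbb Z$ by $\nu(j-2)=q_j$ for $j\ge1$ and $\nu(-\ell-2)=2W_\ell$ for $\ell\ge0$. Thus $\sum_i\nu(i)x^i=1-y(x)$. For a large integer $K$, let $\nu_K$ be its restriction to $[-K,K]$, and put
\[ \Gamma(i)=\sum_{r=0}^K\nu_K^{*r}(i+2),\qquad \widehat\Gamma(x)=\sum_i\Gamma(i)x^i .\]
As $K\to\infty$, the function $\widehat\Gamma$ and its derivative converge to $1/(x^2y(x))$ and its derivative, uniformly on compact subsets of $(c,1]$.

Let $N=2g-1$ and $B=2\lceil\sqrt N\rceil$, and assume $B>K^2+K+2$. Call a list of multiples of $\kappa$ \emph{good} if its entries are at least $B$ and the largest is at least $2B-2$. Let $z_\chi(P)$ be the minimum of $Z_h(p_1,\dots,p_k)$ over the good lists with sum $P$ and the genera $h$ with $2h-2+k=\chi$. We claim that for $5B\le P\le B\chi$,
\begin{equation}\label{eq:rec}
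z_\chi(P)\ge\sum_i\Gamma(i)\,\frac{P+i-4B}{\kappa}\,z_{\chi-1}(P+i).
\end{equation}

To see this, note that $k\le P/B\le\chi$, so $h\ge1$. Apply~\eqref{eq:tutte} to the largest entry $p$. The terms containing a factor $q_j$ or $W_\ell$ only shift $p$, with weights given by $\nu$. Keep those given by $\nu_K$, and expand them again along the same boundary, up to $K$ times. With total weight $\Gamma(i)$, this replaces $p$ by $p+i+2\ge B$. From there we keep two kinds of terms. The first are the mergers with another boundary, whose coefficients sum to $(P-p)/\kappa$. The second are the terms $Z_{h-1}(p',p'',L)$ with $p',p''\ge2B$, of which there are at least $(p+i-4B)/\kappa$. All the resulting lists are good, have sum $P+i$, and correspond to $\chi-1$. This proves~\eqref{eq:rec}.

\paragraph{The optimal trajectory.}
Fix a small $\eps>0$ and let $N_0=\lceil\eps N\rceil$. For $N_0\le i\le N$, define $x_i$ and $P_i$ by
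\[ \int_c^{x_i}xy(x)\,\dd x=\frac{iA}{N},\qquad P_i=\frac NA\,x_i^2y(x_i).\]
The $x_i$ stay in a compact subset of $(c,1]$, on which $y$ is smooth and positive. Hence, uniformly in $i$ as $N\to\infty$,
\begin{equation}\label{eq:path}
P_{i-1}\log\frac{x_i}{x_{i-1}}=1+o(1),\qquad P_{i-1}-P_i=-x_i\,\frac{(x^2y)'(x_i)}{x_i^2y(x_i)}+o(1).
\end{equation}
Let $(\zeta_i)_{N_0<i\le N}$ be independent, with $\P(\zeta_i=j)=\Gamma(j)x_i^j/\widehat\Gamma(x_i)$. Put $Q_N=2\lfloor P_N/2\rfloor$ and $Q_{i-1}=Q_i+\zeta_i$. The variables $\zeta_i$ are bounded, and their means $x_i\widehat\Gamma'(x_i)/\widehat\Gamma(x_i)$ are uniformly close to $P_{i-1}-P_i$ when $K$ is large. Fix $\delta\in(0,1/4)$. By Kolmogorov's inequality, for $K$ large and then $N$ large, the event
\[ \mathcal T=\{|Q_i-P_i|\le\delta P_i\text{ for all }i\}\]
has probability at least $1/2$. Iterating~\eqref{eq:rec} gives
\[ Z_g\ge z_N(Q_N)\ge\E\Big[\mathbf 1_{\mathcal T}\;z_{N_0}(Q_{N_0})\prod_{i>N_0}\widehat\Gamma(x_i)\,\frac{Q_{i-1}-4B}{\kappa}\,x_i^{-\zeta_i}\Big].\]
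On $\mathcal T$, for $K$ and $N$ large, we have $\widehat\Gamma(x_i)(Q_{i-1}-4B)\ge(1-2\delta)N/A$. Summation by parts, with $x_N=1$ and~\eqref{eq:path}, also gives
\[ -\sum_i\zeta_i\log x_i\ge-\sum_iQ_{i-1}\log\frac{x_i}{x_{i-1}}\ge-(1+2\delta)N .\]

\paragraph{The end of the trajectory.}
By Lemma~\ref{lem:action}, $y(x)$ is of order $\sqrt{x-c}$ near $c$. So on $\mathcal T$, the number $Q_{N_0}$ is of order $\eps^{1/3}N$, and exceeds $5N_0$ if $\eps$ is small. Use~\eqref{eq:rec} with only the term $i=-2$, for which $\Gamma(-2)\ge1$, until $\chi=\lceil N^{2/3}\rceil$. Each step gives a factor at least $N_0$.

The remaining boundary length is at least $3N_0$, which is much larger than $\chi$. By Section~\ref{sec:tutte}, every good list is then realized by a map with no other face if its sum is even. If its sum is odd, then some odd $j$ has $q_j>0$, and we use one face of degree $j$. This map has weight at least $\exp(-C\eps^{1/3}N)$, with $C$ independent of $\eps$. Altogether,
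\[ Z_g\ge\Big(\frac{(1-2\delta)N}{\kappa A}\Big)^{N-N_0}N_0^{N_0}\exp\big(-(1+2\delta+C\eps^{1/3})N-o(N)\big).\]
Letting $\delta$ and $\eps$ tend to $0$ completes the proof of Proposition~\ref{prop:Z}. \qed

\section{Asymptotic enumeration}\label{sec:count}

We now prove Theorem~\ref{thm:count}. Fix a sequence $(\ff^n,g_n)$ with parameters $(\al,\theta)$.

\subsection{The upper bound}

Let $\theta^*=1/4$, and let $\alpha_j^*$ be $j^{-3}/4$ if $\kappa$ divides $j$, and $0$ otherwise. Put
\[(\al',\theta')=(1-\eps)(\al,\theta)+\eps(\al^*,\theta^*).\]
Then $\theta',v'>0$. Let $(a',b')$ maximize $G_{\al',\theta'}$, and let $(t,\q)$ be the associated weights. Since $q_j\le1$ by~\eqref{eq:mass}, viewing the root face as a boundary gives
\[ \beta_{g_n}(\ff^n)\;t^{V(\ff^n,g_n)}\prod_jq_j^{f^n_j}\le Z_{g_n}.\]
For every degree allowed in the model, $q_j\ge\eps j^{-3}/8$. As $\sum jf^n_j=2n$, this implies $\frac1n\sum f_j^n\log q_j\to\sum\alpha_j\log q_j$. By Proposition~\ref{prop:Z}, \eqref{eq:weights} and~\eqref{eq:Atheta},
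\begin{align}
\limsup_n\frac1n\log\frac{\beta_{g_n}(\ff^n)}{(n/\kappa)^{2g_n}}&\le2\theta\log\frac{2\theta}{eA}-v\log t-\sum_j\alpha_j\log q_j\nonumber\\
&=-2\theta+2\theta\log\frac{\theta}{\theta'}-v\log v'-\sum_j\alpha_j\log\alpha_j'-\log G_{\al,\theta}(a',b').\label{eq:leg}
\end{align}
Each of $\theta',v',\alpha'_j$ is at least $1-\eps$ times the original parameter. Moreover $G_{\al',\theta'}=G_{\al,\theta}^{1-\eps}G_{\al^*,\theta^*}^{\eps}$, and $G_{\al^*,\theta^*}$ is bounded. By continuity of the maximum, $G_{\al,\theta}(a',b')\to\max G_{\al,\theta}$ as $\eps\to0$. This proves the upper bound. \qed

\subsection{The lower bound}

We first count maps with one long boundary and approximately prescribed faces.

\begin{lem}\label{lem:generic}
Assume that $\al$ has finite support, $v>0$ and $\pi_\infty>0$. There are integers $p_n\sim2\pi_\infty n$ and sequences $\widetilde\ff^n$ supported in the support of $\al$, with $\widetilde f^n_j/n\to\alpha_j$, with the following property. The number of maps of genus $g=\lfloor\theta n\rfloor$ with one boundary of degree $p_n$ and other faces $\widetilde\ff^n$ is at least $(n/\kappa)^{2g}e^{n\varphi(\al,\theta)-o(n)}$.
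\end{lem}

\begin{proof}
Take the weights~\eqref{eq:weights}, and pick a map with probability proportional to its weight in the following set.
\begin{itemize}
\item If $\theta>0$, take all maps of genus $g$ with one boundary. By Proposition~\ref{prop:Z}, a small perturbation of the weights which changes $A$ to $A'$ multiplies the partition function by at most $(A/A')^{2\theta n}e^{o(n)}$.
\item If $\theta=0$, take the planar maps with a marked vertex and one boundary of degree $p_n=2\lfloor\pi_\infty n\rfloor$. Here $a=b$, so the partition function is $tu_{p_n}=e^{-o(n)}$. By~\eqref{eq:BDG}, a perturbation which changes $c=1$ to $c'$ multiplies it by at most $(c')^{2\pi_\infty n}e^{o(n)}$.
\end{itemize}
By item 2 of Lemma~\ref{lem:action}, in both cases the bound is $\exp(n(v\eta+O(\eta^2))+o(n))$ when $t$ is multiplied by $e^\eta$. It is $\exp(n(\alpha_j\eta+O(\eta^2))+o(n))$ when $q_j$ is multiplied by $e^\eta$. This holds for small $\eta$ of either sign. By Chernoff's bound, the random map has $vn+o(n)$ vertices and $\alpha_jn+o(n)$ faces of degree $j$ with high probability. Euler's formula then shows that its boundary has degree $2\pi_\infty n+o(n)$.

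These statistics take polynomially many values, so one value carries a fraction $e^{-o(n)}$ of the partition function. Divide by the common weight of the corresponding maps. The computation~\eqref{eq:leg}, with $(\al',\theta')=(\al,\theta)$ and without its first term if $\theta=0$, gives the result.
\end{proof}

Two surgery operations allow us to adjust the faces and the genus exactly.

\begin{lem}\label{lem:surgery}
Let $\ff$ be a face degree sequence of the model with $|\ff|=n$.
\begin{enumerate}
\item Let $\widetilde\ff\le\ff$ and $p\ge3$ satisfy $p\le2+\sum_j(j-2)(f_j-\widetilde f_j)$. The number of maps of genus $g$ with one boundary of degree $p$ and other faces $\widetilde\ff$ is at most $\beta_g(\ff)$.
\item Let $h\ge1$ satisfy $V(\ff,g+h)\ge\kappa$, and put $k=2h+\kappa-1$. Then
\[ \beta_{g+h}(\ff)\ge\frac{(2h)!}{(2h+1)\,4^k\binom nk}\,\beta_g(\ff).\]
\end{enumerate}
\end{lem}

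\begin{proof}
For the first item, we may assume that such a map exists, so that the two sides of the inequality on $p$ have the same parity. Glue the faces of $\ff-\widetilde\ff$ along a tree and fold, to obtain a fixed disc of perimeter $p$. Filling its hole is an injection into the maps counted by $\beta_g(\ff)$.

For the second item, a map counted by $\beta_g(\ff)$ has at least $k+1$ vertices, so it contains a tree with $k$ edges. Ungluing these edges leaves a pattern with one hole of perimeter $2k$. Fill it with a one-face map of genus $h$ with $\kappa$ vertices, in one of at least $(2h)!/(2h+1)$ ways. The faces are unchanged and the genus is now $g+h$. To go back, it is enough to know the $k$ new edges and the non-crossing matching which formed the tree.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:count}]
If $h\le\delta n$, the factor in item 2 is at least $(n/\kappa)^{2h}e^{-\delta'n-o(n)}$, where $\delta'\to0$ as $\delta\to0$. It therefore suffices to prove the lower bound, up to an arbitrarily small exponential loss, for some genus between $g_n-\delta n$ and $g_n$, with $\delta$ arbitrarily small.

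Assume first that $\sum\alpha_j<1$. Put $\alpha'_j=(1-\eps)\alpha_j\mathbf 1_{j\le1/\eps}$ and $\theta'=(1-\eps)\theta$. These parameters satisfy the assumptions of Lemma~\ref{lem:generic}. Choose $\rho<1$, tending to $1$ as $\eps\to0$, such that
\[ \rho\Big(1-\sum_j\alpha'_j\Big)<1-\sum_j\alpha_j .\]
Apply Lemma~\ref{lem:generic} to $(\al',\theta')$ at size $\lfloor\rho n\rfloor$. The resulting $p+\sum(j-2)\widetilde f_j$ is equivalent to $2\rho n(1-\sum\alpha'_j)$, whereas $\sum(j-2)f^n_j\sim2n(1-\sum\alpha_j)$. So item 1 of Lemma~\ref{lem:surgery} applies for $n$ large. With $g'=\lfloor\theta'\lfloor\rho n\rfloor\rfloor\le g_n$, it gives
\[ \beta_{g'}(\ff^n)\ge(\rho n/\kappa)^{2g'}e^{\rho n\varphi(\al',\theta')-o(n)} .\]
We conclude by letting $\eps\to0$, since $\varphi$ is continuous.

If $\sum\alpha_j=1$, then $\theta=v=0$ and $V(\ff^n,0)=o(n)$. Let $F=\sum f_j^n$. By the cycle lemma for plane trees, there are at least $(F-2)!/\prod f^n_j!$ rooted ways to glue all the faces along a tree. Folding the $o(n)$ free sides gives a planar map, and each map is obtained $e^{o(n)}$ times. Hence $\beta_0(\ff^n)\ge\exp(-n\sum\alpha_j\log\alpha_j-o(n))$. This is enough, because $\max G\ge G(0,0)=1$.
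\end{proof}

There are $e^{O(\sqrt n)}$ face degree sequences with $n$ edges. By compactness of the parameter set, Theorem~\ref{thm:count} implies the crude bounds
\begin{equation}\label{eq:crude}
\#\{\text{maps of genus $g$ with at most $n$ edges}\}\le C^nn^{2g},\qquad \beta_{g_n}(\ff^n)\ge C^{-n}n^{2g_n}.
\end{equation}

\section{Planarity and the spatial Markov property}\label{sec:markov}

We keep the sequence $(\ff^n,g_n)$, and fix a maximizer of $G$ and the weights~\eqref{eq:weights}. For a finite map $M$, let $\mathcal L(M)$ be the law of $M$ rerooted at a uniform side.

\begin{defn}
A probability measure $\mu$ on maps is a \emph{candidate} if, along a subsequence, there are sets $\B_n$ of maps counted by $\beta_{g_n}(\ff^n)$ such that $|\B_n|\ge e^{-o(n)}\beta_{g_n}(\ff^n)$ and $\mathcal L(M)\to\mu$ uniformly over $M\in\B_n$.
\end{defn}

In this section we fix a candidate $\mu$. It is supported on infinite maps. We write $\mu(m)$ for the probability that $m\subset M$ under $\mu$. If $\kappa=2$, we only consider bipartite patterns, since the others have probability $0$.

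\subsection{Replacing patterns}

Let $m$ and $m'$ have the same type. There is a bijection between their free sides which commutes with $\widehat\tau$ and respects the cyclic order of the infinite holes along each boundary component. If $\kappa=2$, we can make it preserve colours by shifting it in some of the holes. It matches the two tails of each infinite face of $m$ with those of an infinite face of $m'$. Hence there are arbitrarily large truncations $\overline m,\overline m'$ whose free sides and segment ends correspond.

An occurrence of $\overline m$ in a finite map can now be \emph{replaced} by $\overline m'$. Each free side of $\overline m'$ inherits the gluing of the corresponding side, and each segment takes the place of the corresponding segment in its face. This operation is reversible, preserves connectivity and (if $\kappa=2$) bipartiteness, and can be performed on disjoint occurrences simultaneously.

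Apart from exchanging the finite faces and internal vertices of $m$ for those of $m'$, it changes neither the number of faces nor the number of vertices. For the vertices, this is because $\tau\iota$ induces the same permutation on the sides other than the glued sides of the occurrence. Only the degrees of the faces containing segments may change. By Euler's formula, the genus increases by the genus of $m'$ minus that of $m$.

We next record the effect of such changes on the enumeration. Write
\[ z_0=v,\quad \rho_0=\frac{h_2\Lambda}{2},\qquad z_j=\alpha_j,\quad\rho_j=\frac{jh_2}{2h_j}\quad(j\ge1),\]
so that $t=z_0\rho_0$ and $q_j=z_j\rho_j$. Let $\widetilde\ff^n$ have $O(n)$ edges, with $V(\widetilde\ff^n,g_n)/n\to z'_0$ and $\widetilde f_j^n/n\to z'_j$. Assume that $z'-z$ has finite support, that $z'_0=0$ if $v=0$, and that $S=1+\sum_i(z'_i-z_i)>0$. Then $|\widetilde\ff^n|\sim Sn$ by Euler's formula. Apply Theorem~\ref{thm:count} to both sequences, and bound the new maximum from below by the value at our fixed point $(a,b)$. This gives
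\begin{equation}\label{eq:pert}
\limsup_n\frac1n\log\frac{\beta_{g_n}(\widetilde\ff^n)}{\beta_{g_n}(\ff^n)}\le S\log S-\sum_{i\ge0}\big(z'_i\log(z'_i\rho_i)-z_i\log(z_i\rho_i)\big).
\end{equation}
If $z'_i=z_i+\eps d_i$, where $d_i=0$ whenever $z_i=0$, the right-hand side is
\begin{equation}\label{eq:pert2}
-\eps\Big(d_0\log t+\sum_{j\ge1}d_j\log q_j\Big)+O(\eps^2).
\end{equation}

\begin{prop}\label{prop:switch}
Let $m,m'$ be patterns of the same type, with $m'$ planar.
\begin{enumerate}
\item If $w(m)=0$, or if $m$ is not planar, then $\mu(m)=0$.
\item If $m$ is planar and both weights are positive, then $\mu(m)/w(m)=\mu(m')/w(m')$.
\item If $m$ is a disc of finite perimeter $p$, then $\mu(m)\le w(m)h_p/h_2$.
\end{enumerate}
\end{prop}

\begin{proof}
If $w(m)=0$, then $m$ has a face of degree $j$ with $\alpha_j=0$, or an internal vertex while $v=0$. In both cases there are $o(n)$ occurrences, so $\mu(m)=0$.

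Assume now that $\mu(m)>0$, and fix matching truncations. If $K_n\to\infty$ slowly enough, each $M\in\B_n$ has at least $(2\mu(m)-o(1))n$ occurrences of $\overline m$ whose segments lie in faces of degree at least $K_n$. There are only $o(n)$ such faces. Let $k=\lfloor\eps n\rfloor$ with $\eps$ small. The number of ways to choose $M\in\B_n$ and $k$ of these occurrences, disjoint and avoiding the root of $M$, is at least
\begin{equation}\label{eq:input}
e^{-o(n)}\beta_{g_n}(\ff^n)\,\frac{\big((2\mu(m)-C\eps)n\big)^k}{k!}.
\end{equation}
Replacing them gives, injectively, a map $M'$ with $k$ marked occurrences of $\overline m'$.

If $m$ is not planar, then $M'$ has genus at most $g_n-k$. By~\eqref{eq:crude} there are at most $C^nn^{2g_n-2k}$ outputs, which contradicts~\eqref{eq:input}. This proves item 1.

For item 2, apply~\eqref{eq:pert} and~\eqref{eq:pert2} to the most frequent face degree sequence of $M'$. The number of possible maps $M'$ is at most
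\[ \beta_{g_n}(\ff^n)\,\big(w(m)/w(m')\big)^ke^{O(\eps^2)n+o(n)} .\]
Each of them has at most $(2\mu(\overline m')+C\eps)n$ occurrences of $\overline m'$, because those which avoid the modified sides were already in $M$. Comparing with~\eqref{eq:input} and taking $k$-th roots, we get
\[ 2\mu(m)-C\eps\le e^{O(\eps)}\,\frac{w(m)}{w(m')}\,\big(2\mu(\overline m')+C\eps\big).\]
Let $\eps\to0$, and then let the truncations grow. We obtain $\mu(m)/w(m)\le\mu(m')/w(m')$, which is trivially true if $\mu(m)=0$ too. Exchanging $m$ and $m'$ gives equality.

For item 3, take for $m'$ a single face of degree $p$. The face degree sequence $\widetilde\ff^n$ of $M'$ is now determined, and there are at most $\beta_{g_n}(\widetilde\ff^n)\binom{\widetilde f^n_p}{k}p^k$ outputs. Write $z'=z''+\eps\mathbf 1_p$, where $z''$ accounts for the removal of the copies of $m$. Then
\[ \frac1n\log\Big(\frac{k!}{n^k}\binom{\widetilde f^n_p}{k}\Big)\to z'_p\log z'_p-z''_p\log z''_p-\eps .\]
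The term $z'_p\log z'_p$ cancels with the one in~\eqref{eq:pert}, so we can expand in $\eps$ even if $\alpha_p=0$. The number of outputs is at most
\[ \beta_{g_n}(\ff^n)\,\frac{n^k}{k!}\Big(\frac{p\,w(m)}{\rho_p}\Big)^ke^{O(\eps^2)n+o(n)} .\]
Comparing with~\eqref{eq:input} gives $2\mu(m)\le p\,w(m)/\rho_p=2w(m)h_p/h_2$.
\end{proof}

\subsection{Short cycles bound finite planar maps}

\begin{prop}\label{prop:cycles}
Let $m$ be a disc and $d$ a free side of $m$. For $\mu$-almost every map $M$ containing $m$, one of the children of $m$ at $d$ is contained in $M$.
\end{prop}

\begin{proof}
If $d$ is glued in $M$ to a face outside $m$ or to $\widehat\tau^{\pm1}d$, the claim is clear, since $M$ is infinite. Otherwise $d$ is glued to another free side $d'$. Gluing $d$ to $d'$ in $m$ gives a planar pattern $m^\circ$ with two boundary components.

Suppose that $d$ and $d'$ are in different holes, which are then infinite. When $d'$ moves along its hole by even steps, the type and weight of $m^\circ$ do not change. By Proposition~\ref{prop:switch}, we get infinitely many disjoint events of the same probability. Hence $\mu(m^\circ)=0$.

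Suppose that $d$ and $d'$ are in the same hole, so that $m^\circ$ has one or two finite holes. Let $\mathcal E$ be the event that $m^\circ\subset M$ but no finite hole of $m^\circ$ is filled in $M$ by a finite map. Non-planar fillings have probability $0$ by Proposition~\ref{prop:switch}, so it remains to show that $\mu(\mathcal E)=0$. Assume the contrary. Then there are $\delta>0$ and $K_n\to\infty$ such that each $M\in\B_n$ has $k=\lceil\delta n\rceil$ disjoint occurrences of a fixed large truncation of $m^\circ$ with the following properties. They avoid the root, their segments lie in faces of degree at least $K_n$, and none of their finite holes is filled by a map with fewer than $K_n$ edges. We fix such a family in each $M$.

\emph{Step 1: cutting.} We \emph{cut} an occurrence by replacing it with two disjoint discs, called \emph{caps}, one for each boundary component. The cap of a finite hole is a single face. Cutting all $k$ occurrences breaks $M$ into connected \emph{pieces}. Let $\mathcal G$ be the connected multigraph whose vertices are the pieces and whose edges are the occurrences. Let $\varrho$ be its number of edges outside a spanning tree.

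Cutting only these $\varrho$ occurrences gives a connected map of genus $g_n-\varrho$ with $O(n)$ edges. We recover $M$ by choosing the roots of the caps and pairing them, in at most $C^n\varrho!$ ways. By~\eqref{eq:crude}, the number of $M\in\B_n$ with $\varrho\ge n/\sqrt{\log n}$ is at most $C^nn^{2g_n}e^{-n\sqrt{\log n}}$, which is less than $|\B_n|$. We can thus choose $M\in\B_n$ with $\varrho=o(n)$.

\emph{Step 2: most pieces have degree two.} Only $o(n)$ pieces contain a face which carries a segment. Any other leaf of $\mathcal G$ fills a finite hole, so it has at least $K_n$ edges. Hence $\mathcal G$ has $o(n)$ leaves. The sum of $\deg-2$ over its vertices is $2\varrho-2=o(n)$. Therefore the vertices of degree other than $2$ have total degree $o(n)$, and so does any set of $o(n)$ vertices.

If $m^\circ$ has an infinite face, all $k$ edges of $\mathcal G$ are incident to the $o(n)$ pieces carrying segments. This is a contradiction. So $m^\circ$ is finite, and has two finite holes.

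\emph{Step 3: long tubes.} Call a \emph{tube} a pattern obtained from a finite map with two boundaries by substituting a hole of a copy of $m^\circ$ for each boundary. It is rooted in the first copy. Tubes have finitely many types. Each of these types contains a planar pattern, namely a face with two of its sides glued. By Proposition~\ref{prop:switch}, non-planar tubes have probability $0$, and planar ones satisfy $\mu(m')\le Cw(m')$. By~\eqref{eq:cyl} for general maps,
\begin{equation}\label{eq:tubes}
\sum_{m'\text{ tube}}\mu(m')<\infty .
\end{equation}
On the other hand, fix $J\ge1$. By Step 2, all but $o(n)$ edges $o_0$ of $\mathcal G$ start a path $o_0,\dots,o_J$ of distinct edges whose $J$ intermediate pieces have degree $2$. Each piece is intermediate in at most $2J$ such paths, and the pieces have at most $n$ edges in total. So for at least $\delta n/3$ choices of $o_0$, the intermediate pieces have at most $4J/\delta$ edges in total. For such a path and each $1\le i\le J$, the occurrences $o_0$ and $o_i$, with everything between them, form a tube rooted in $o_0$. These $J$ tubes are distinct, and belong to a finite set independent of $n$. The sum in~\eqref{eq:tubes} is thus at least $J\delta/6$. Since $J$ is arbitrary, this is a contradiction.
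\end{proof}

\section{Identification of the limit}\label{sec:end}

\subsection{Proof of Theorem~\ref{thm:local}}

\paragraph{All candidates satisfy~\eqref{eq:law}.}
Let $\mu$ be a candidate, and let $\mu^*(m)$ be the right-hand side of~\eqref{eq:law}. By Proposition~\ref{prop:cycles}, $\mu(m)$ is the sum of $\mu(m')$ over the children $m'$ of $m$ at any given free side. The same holds for $\mu^*$ by~\eqref{eq:harm} and~\eqref{eq:mass}, since $\gamma=h_2\pi_\infty$ and $(a-b)\gamma=y$.

By Proposition~\ref{prop:switch}, there are constants $c_r$ such that $\mu(m)=c_rw(m)$ for all discs with $r\ge1$ infinite faces. The root face has law $\pi$ under $\mu$, so $c_1=\pi_\infty$. Summing over children and using~\eqref{eq:mass} gives $c_r=(1-y)c_r+c_{r+1}$. Hence $\mu=\mu^*$ on these discs.

By item 3 of Proposition~\ref{prop:switch}, we now have $\mu\le\mu^*$ on all discs. Equality for a disc therefore forces equality for all its children. Equality holds for a single face, because $q_jh_j/h_2=\pi_j$. By Section~\ref{sec:peel}, it holds for every disc.

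\paragraph{Uniqueness and convergence.}
Explore a random infinite map satisfying~\eqref{eq:law} by starting from the root face, and always passing to the child at a free side closest to the root. Such a child exists almost surely, and~\eqref{eq:law} determines the law of the exploration. Every side is eventually glued, so~\eqref{eq:law} determines the law of the map.

Let $\mathcal F$ be a closed set of probability measures such that $\P(\mathcal L(M_{\ff^n,g_n})\in\mathcal F)\ge e^{-o(n)}$ along a subsequence. The space of measures is compact. Using finer and finer finite covers and a diagonal extraction, we find a candidate in $\mathcal F$. Taking for $\mathcal F$ the whole space proves that $\MM$ exists. Since its law is the only candidate, we also obtain~\eqref{eq:conc}. Convergence in distribution follows because $M_{\ff^n,g_n}$ is invariant under uniform rerooting.

\paragraph{Vertex degrees.}
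The inverse degree of the root vertex is a continuous function, so its expectation in $\MM$ is $\lim V(\ff^n,g_n)/(2n)=v/2$. If $v=0$, the root vertex is thus infinite.

Let $v>0$. Then $t>0$, and $\pi_j>0$ for some $3\le j\le\infty$. As long as the root vertex is not internal, it lies between two consecutive free sides, and we pass to a child at one of them. If the perimeter is infinite, these two sides are glued together with probability $t$. If it is $p\ge3$, this has probability $th_{p-2}/h_p\ge t/3$. If $p\le2$, then with probability bounded below, two faces of degree $j$ are discovered and bring the perimeter to at least $3$. So the root vertex becomes internal almost surely.

In both cases the conclusion extends to all vertices, because the law of $\MM$ is invariant under moving the root by $\tau$ or $\iota$. \qed

\medskip
Each step of the exploration discovers an infinite face with probability $y$ or $\gamma/h_p\ge y$. This justifies the claim in the introduction that there are infinitely many of them when $y>0$.

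\subsection{Uniqueness of the maximizer and proof of Corollary~\ref{cor:even}}

\begin{prop}\label{prop:unique}
If $\pi_2<1$, then $G$ has a unique maximizer, which depends continuously on $(\al,\theta)$.
\end{prop}

\begin{proof}
All parameters are attained by some sequence of general maps: take $f^n_j=\lfloor\alpha_jn\rfloor$, put the remaining sides in one face, and take the largest possible genus not exceeding $\theta n$. We proved Theorem~\ref{thm:local} for an arbitrary maximizer, so all maximizers give the same law~\eqref{eq:law}.

Since $\sum\alpha_j\le1$ and $\pi_2<1$, we have $\pi_j>0$ for some $3\le j\le\infty$. So there are discs of positive probability whose perimeter is infinite or arbitrarily large. Given such discs, the probabilities of a folding and of a new face of degree $i$ tend to $t$ and $q_i$. Thus the law determines the weights, which determine $(s,R)$, and hence $(a,b)$, by Lemma~\ref{lem:least}. Continuity follows from uniqueness, from the continuity of $\max G$, and from the joint upper semicontinuity of $G$ (see Appendix~\ref{app:max}).
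\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
As $v>0$, we have $q_2=\pi_2<1$. For even weights the least solution of~\eqref{eq:bal} has $s=0$, so $a+b=1$ and $h_2=1$. With $R=1/(4\omega)$, we have
\[ h_{2j}=\sum_{i<j}\binom{2i}iR^i,\qquad \bar u_{2j-1}=\binom{2j-1}jR^{j-1},\qquad \frac{2R}{\Lambda}=\frac{\operatorname{arccosh}\sqrt\omega}{\sqrt{\omega(\omega-1)}} .\]
The second equation of~\eqref{eq:bal} is then~\eqref{eq:omega}.

Fix $\al$ and let $\theta$ vary. At $\theta=0$ we have $R=1/4$. At $v=0$ we have $t=0$, so $R=0$ by Lemma~\ref{lem:least}. By continuity, every $\omega\ge1$ comes from some $\theta$, and the right-hand side of~\eqref{eq:omega} is the corresponding value of $v$. Two solutions of~\eqref{eq:omega} thus come from the same $\theta$, and are equal.

Finally, a disc of perimeter $2p$ with faces of degrees $2j_1,2j_2,\dots$ has $1-p+\sum(j_i-1)$ internal vertices. So if $\pi_\infty=0$, then~\eqref{eq:law} is the Boltzmann property of~\cite{BL2}, with weight $t^{j-1}q_{2j}$ for a face of degree $2j$. By~\eqref{eq:bal}, this is the expression given there for $q_j^{(\omega)}$.
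\end{proof}

\appendix
\section{Appendix: proofs of technical lemmas}

\subsection{The maximizers of $G$: proof of Lemma~\ref{lem:max}}\label{app:max}

Since $1\le h_j\le j$ and $\sum j\alpha_j\le2$, the series $\sum\alpha_j$ and $\sum\alpha_j\log(j/h_j)$ converge uniformly in all variables. Hence $G$ is continuous on $T$, and jointly upper semicontinuous in $(\al,\theta,a,b)$. At each interior point of $T$, it is positive and continuous in $(\al,\theta)$. So its maximum is attained, positive and continuous. The inequality $-\alpha_j\log\alpha_j\le3\alpha_j\log j+j^{-3}$ shows that the series in $\varphi$ converges uniformly, so $\varphi$ is continuous too.

Let $(a,b)$ be a maximizer. As $G(a,b)>0$, we have $a>b$ if $\theta>0$, and $b>0$, hence $t>0$, if $v>0$. The value of $\gamma$ follows from~\eqref{eq:weights}. It remains to check~\eqref{eq:bal}.

By~\eqref{eq:dH}, we have $(a\partial_a+b\partial_b)h_j=ju_{j-1}-h_j$. Therefore
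\[ (a\partial_a+b\partial_b)\log G=\frac2{h_2}\Big(s-\sum_jq_ju_{j-1}\Big),\]
where~\eqref{eq:hom} justifies the termwise differentiation. If $0<s<1$, this derivative vanishes. If $s=0$, it is nonnegative by maximality and nonpositive by its expression. If $s=1$, then $\theta=v=0$, $u_i=1$ and $q_j=\alpha_j$, so $\sum q_ju_{j-1}=1$. The first equation of~\eqref{eq:bal} thus always holds.

The second one is trivial if $b=0$, since then $t=R=0$. If $a>b>0$, write $G=(\log\frac ab)^{-v}\frac{H_2}2\prod(j/H_j)^{\alpha_j}$. By~\eqref{eq:dH} and the first equation,
\[ 0=\frac{H_2}2(\partial_a-\partial_b)\log G=(a+b)\Big(1-\frac tR-\sum_jq_j\bar u_{j-1}\Big).\]
If $a=b>0$, then $\theta=0$, $\Lambda=a$, and~\eqref{eq:hom} is an equality. Hence
\[ \frac ta+a\sum_jq_j\bar u_{j-1}=\frac{h_2}2\Big(v+\sum_j\alpha_j\Big)-s=\frac{1-s}{2}=a,\]
which is again the second equation. \qed

\subsection{Minimality: proof of Lemma~\ref{lem:least}}\label{app:least}

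The Jacobian matrix at $(s,R)$ of the right-hand sides of~\eqref{eq:bal} is
\[ J=\begin{pmatrix}B_0&B_1\\RB_1&B_0\end{pmatrix},\qquad B_0=\sum_{j\ge2}(j-1)q_ju_{j-2},\quad B_1=\sum_{j\ge2}(j-1)q_j\bar u_{j-2}.\]
If $R>0$, it has the positive left eigenvector $(1,R^{-1/2})$. By~\eqref{eq:hom}, the eigenvalue satisfies
\begin{equation}\label{eq:eig}
B_0+\sqrt RB_1\le\sum_jq_jh_{j-1}=1-\gamma,
\end{equation}
with equality if $a=b$.

Let $(s_0,R_0)$ be the least solution, and assume that $D=(s-s_0,R-R_0)\ne0$. Every monomial is convex on the segment between the two solutions, so $D\le JD$. Multiply by the eigenvector. If $R=0$, then $D_2=0$, and we use instead the first row and $B_0\le1-\gamma$. In both cases we find that $\gamma=0$, and that every monomial in~\eqref{eq:bal} is affine on the segment.

Since $\gamma=0$ and $q_2<1$, some $j\ge3$ has $q_j>0$. The monomial $s^{j-1}$ of $u_{j-1}$ forces $D_1=0$. Thus $D_2>0$, and $u_{j-1}$ is constant on the segment. If $j$ is odd, this is impossible because $u_{j-1}$ contains the monomial $R^{(j-1)/2}$. If $j$ is even, $R\bar u_{j-1}$ contains $R^{j/2}$, which is not affine. \qed

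\subsection{The integral $A$: proof of Lemma~\ref{lem:action}}

For $x\in[c,1]$, let $(a_x,b_x)\in T$ correspond to $(s/x,R/x^2)$. By homogeneity, the weights $t/x^2$ and $q_jx^{j-2}$ are balanced at this point, with $\gamma$ replaced by
\[ \gamma(x)=1-\sum_jq_j\sum_{i=0}^{j-2}u_ix^{j-2-i}\in[\gamma,1].\]
As $t>0$, we have $q_2<1$. So either $\gamma>0$ or some $j\ge3$ has $q_j>0$, and in both cases $\gamma(x)>0$ for $x<1$. By Euler's formula, the planar partition functions of the new weights are $W_\ell x^{-\ell-2}$. Hence~\eqref{eq:mass} gives
\[ xy(x)=x(a_x-b_x)\gamma(x)=\gamma(x)\sqrt{(x-s)^2-4R}.\]

Now consider
\[ \mathcal A(x,a,b)=x^2\,\frac{H_2(a,b)}2-\sum_jq_jx^j\,\frac{H_j(a,b)}j-t\log\frac ab .\]
It can be differentiated term by term, by~\eqref{eq:dH} and since $\sum q_j\le1$. By~\eqref{eq:dH} and~\eqref{eq:bal} for the rescaled weights, its partial derivatives in $a$ and $b$ vanish at $(x,a_x,b_x)$. Therefore
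\[ \frac{\dd}{\dd x}\mathcal A(x,a_x,b_x)=xH_2(a_x,b_x)-\sum_jq_jx^{j-1}H_j(a_x,b_x)=x(a_x-b_x)\gamma(x)=xy(x).\]
At $x=c$ we have $a_x=b_x>0$, so $\mathcal A=0$. This proves~\eqref{eq:A}.

For item 2, the spectral radius of $J$ is less than $1$ by~\eqref{eq:eig}, so the implicit function theorem applies to~\eqref{eq:bal}. The perturbed solution is nonnegative. Indeed $R>0$, and if $s=0$ then all degrees in the support are even, so $s$ remains $0$. If $a>b$, the conditions $c<1$ and $\gamma>0$ persist, so the perturbed weights are balanced. The formula for $\dd A$ then follows from~\eqref{eq:A} and the vanishing of the partial derivatives in $a$ and $b$. If $a=b$, differentiate~\eqref{eq:bal} and multiply by $(1,R^{-1/2})$. Since $\dd c=\dd s+\dd R/\sqrt R$, the equality cases of~\eqref{eq:hom} and~\eqref{eq:eig} give
\[ \dd c=(1-\gamma)\,\dd c+\frac{\dd t}a+\sum_j\frac{h_j}j\,\dd q_j ,\]
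as claimed. \qed

\end{document}
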